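\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cl}{Claim}
\newtheorem{defn}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\title[An Arctic Curve Theorem for Random-Cluster Groves]{An Arctic Curve Theorem for Percolation and Random-Cluster Groves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Petersen and Speyer proved that a large random grove, a spanning
forest of a triangle with nested boundary connections, is frozen
outside the inscribed circle. Groves are the $q\to0$ limit of the
critical random-cluster model conditioned on these connections.

We treat the conditioned model for every $q>0$, including critical
bond percolation. It is generated by a shuffling algorithm, its three
frozen corners are bounded in the limit by explicit algebraic arcs
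that depend on $q$, and at every interior point of these arcs the
frozen boundary has GUE Tracy--Widom fluctuations of order $n^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{random-cluster model} on a finite graph gives each set
$\omega$ of open edges a probability proportional to
\[\Big(\frac{p}{1-p}\Big)^{|\omega|}q^{k(\omega)},\]
where $k(\omega)$ is the number of connected components. It is bond
percolation when $q=1$, it represents the Ising and Potts models when
$q=2,3,\ldots$, and it degenerates to spanning forests as $q\to0$. On
the triangular lattice one value of $p$ is singled out by the
\emph{star-triangle relation}:
\begin{equation}\label{eq:crit}
\frac{p}{1-p}=\delta x,\qquad \delta=\sqrt q,\qquad
3x^2+\delta x^3=1,\qquad 0<x<1/\sqrt3 .
\end{equation}
We fix this value and call the model \emph{critical}.\footnote{The
name is justified for $q\geq1$ by \cite{BDC}. We use only the
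relation \eqref{eq:crit}.}

Our motivation comes from the limit $q\to0$. Carroll and Speyer
\cite{CS} interpreted the cube recurrence in terms of \emph{groves},
which in the standard case are spanning forests of a triangle whose
boundary vertices are connected in three nested families. Petersen and
Speyer \cite{PS} showed that a large uniformly random grove is frozen
outside the inscribed circle, as is a domino tiling of an Aztec diamond
\cite{JPS}, and they raised the question of how the frozen boundary
fluctuates. Baryshnikov and Pemantle \cite{BP} later found the edge
probabilities inside the circle, and George \cite{G} found arctic
curves for periodic weights. These results on groves all rest on linear
recurrences for edge probabilities, and we know of no such recurrence
when $q>0$.

We shall see that the arctic phenomenon persists for every $q>0$.
Condition the critical model on a triangle of side $n$ to have the
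boundary connections of a grove. We prove that the three corners
freeze, and that in barycentric coordinates $(r,s,t)$ the frozen region
at the corner $r=s=0$ converges to the region $t\geq\kappa(r,s)$, where
\begin{equation}\label{eq:kappa}
\kappa(r,s)=\inf_{x<y<1/x}\big(s\,h(y)+r\,h(1/y)\big),\qquad
h(y)=\frac{x}{y-x}+\frac{Y}{y+Y},
\end{equation}
and $Y=\delta+1/x$. We also prove that the frozen boundary fluctuates
on the scale $n^{1/3}$ according to the GUE Tracy--Widom law. Both
statements are in Theorem \ref{thm:main}. As $q$ runs from $0$ to
$\infty$, the arctic curve moves from the inscribed circle to the
triangle joining the midpoints of the sides.

For the Aztec diamond such fluctuations follow from a determinantal
structure \cite{J}. Without that structure, the closest results concern
the six-vertex model with domain-wall boundary conditions. Its arctic
curve was established by Aggarwal \cite{A} at the ice point, and by
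Liao and Zhang \cite{LZ} and Mucciconi and Vijay \cite{MV} for weights
$a,b\leq c$. Its edge fluctuations were found by Li \cite{Li} and Liao
\cite{L} at the ice point, and in \cite{LZ} for $a,b\leq c$. The proofs
for general weights resample lattice paths using a local, monotone
Gibbs property. Our conditioning is not local, and the six-vertex model
into which it translates has signed or complex boundary weights, so we
argue differently.

Section \ref{sec:shuf} extends grove shuffling to all $q$. Section
\ref{sec:freeze} replaces the indicator of freezing by a nearby complex
random variable, and Section \ref{sec:formula} computes its expectation
exactly as a series of contour integrals. The $k$th term of the series
contains a product of $4k^2$ factors, and controlling this product is
the main analytic difficulty. We do so in Section \ref{sec:asym} by
absorbing it into a Cauchy determinant of size $2k$.

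\subsection{Random-cluster groves}

Let $e_1,e_2,e_3$ be the unit vectors. The triangle $T_n$ has vertices
$(i,j,k)\in\mathbb{Z}_{\geq0}^3$ with $i+j+k=n$, two being adjacent
when they differ by some $e_a-e_b$. For each corner and each
$1\leq m\leq n/2$, declare equivalent the two boundary vertices at
distance $m$ from that corner. The equivalence classes are the three
corners, three families of nested pairs and, when $n$ is even, the
triple of midpoints.

\begin{defn}
A \emph{$q$-grove} of order $n$ is a sample of the critical
random-cluster model on $T_n$, conditioned on the event that two
boundary vertices are joined by an open path if and only if they are
equivalent.
\end{defn}

A $q$-grove may contain cycles, and components that miss the boundary.
As $q\to0$ both disappear, leaving the uniform simplified grove of
\cite{PS}. From now on $q>0$ is fixed, and constants may depend on it.

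\subsection{Curves on stepped surfaces}

Let $B$ be a box with integer sides in the positive octant, with a
corner at the origin. A \emph{stack} is a set of unit cubes of $B$ that
is closed under moving toward the coordinate planes. Its
\emph{surface} consists of the exposed unit squares, or \emph{tiles},
on the cubes and on the three walls of $B$ through the origin. Seen
from the direction $(1,1,1)$, it is a rhombus tiling of a hexagon. The
boundary of the hexagon consists of three arcs
$\partial_1,\partial_2,\partial_3$, where the $a$th coordinate vanishes
on $\partial_a$.

A tile with lowest vertex $u$ and sides $e_a,e_b$ has a \emph{short}
diagonal from $u$ to $u+e_a+e_b$ and a \emph{long} diagonal from
$u+e_a$ to $u+e_b$. A \emph{configuration} chooses one diagonal in each
tile, and we call the tile short or long accordingly. The components of
the resulting graph on the vertices of the surface are \emph{clusters}.
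In each tile draw the two segments that join midpoints of sides and are
parallel to the chosen diagonal. These join up into \emph{curves}, each
of which is a closed \emph{loop} or a \emph{strand} with its ends on
the boundary. Every edge of the surface is crossed by exactly one
curve. Every curve cuts the hexagon in two, so the clusters form a tree
whose edges are the curves. The \emph{weight} of a configuration is
\[x^{\#\text{long tiles}}\,\delta^{\#\text{loops}},\]
and its \emph{pattern} is the pairing of boundary edges made by the
strands.

In the \emph{ground configuration} the stack is empty and every tile is
short. There are no loops, and each strand crosses one coordinate axis
and runs monotonically outward along the two adjacent walls. Its
pattern $\tau$ is the only one in which no strand has both ends on the
same arc $\partial_a$. Indeed, in such a pattern the lengths of the
arcs determine how many strands join each two of them, and planarity
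determines the rest.

\subsection{Shuffling}\label{sec:shuf}

Adding a cube to a stack replaces three tiles by three parallel tiles.
We update the configuration on them as follows.
\begin{itemize}
\item If two or three old tiles are long, no new tile is long.
\item If exactly one old tile is long, only the new tile parallel to it
is long.
\item If no old tile is long, then each pair of new tiles is the set of
long tiles with probability $x^2$, and all three are long with
probability $\delta x^3$.
\end{itemize}
This is the classical star-triangle coupling (see \cite{DLM}, and
\cite{HM} for its use on a whole box of cubes). At $\delta=0$ it is the
move of \cite{CS,PS}.

Let $\pi_n$ be the stack in $[0,n]^3$ of all cubes whose lowest vertex
has coordinate sum at most $n-2$. The \emph{central} tiles of its
surface are those whose lowest vertex has sum $n-1$. Their long
diagonals are exactly the edges of $T_n$.

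\begin{thm}\label{thm:shuf}
Start from the ground configuration and add the cubes of a stack one at
a time, in any admissible order.
\begin{enumerate}
\item[(a)] Each configuration with pattern $\tau$ is produced with
probability equal to its weight, and these weights sum to $1$.
\item[(b)] For the stack $\pi_n$, the chosen long diagonals form a
$q$-grove of order $n$.
\end{enumerate}
\end{thm}

\begin{proof}
First take the empty stack and a configuration with pattern $\tau$. The
corners $(a,0,0)$ and $(0,b,0)$ of $B$ are separated by $a+b$ strands.
A path between them with steps $-e_1$ and $e_2$ has $a+b$ edges, so no
curve crosses it twice. For each tile of this wall there is such a path
through $u+e_1,u,u+e_2$, so the tile is short. The other walls are
alike, and (a) holds for the empty stack.

The three tiles involved in a move fill a small hexagon, whose six
sides they pair in one of five ways. One pairing arises from no long
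tile, with weight $1$. Three arise from a single long tile, with weight
$x$ each. The last arises from two or three long tiles, with total
weight $3x^2+\delta x^3=1$, since three long diagonals enclose a loop.
The same holds after the move, with the first and last pairings
exchanged. Thus the move keeps the pairing, and chooses among the new
states with that pairing in proportion to their weights. The total
weight of each pairing is unchanged, so (a) follows by induction.

For $\pi_n$, the tiles that are not central are never touched and
remain short. They join the boundary vertices of $T_n$ to the boundary
of the hexagon by disjoint paths such as
$(i,j,0),(i+1,j+1,0),\ldots$. In the ground configuration $(i,j,0)$ is
joined to $(i,0,j)$ through $(i-j,0,0)$ when $i\geq j$. So the pattern
is $\tau$ exactly when the set $\omega$ of long diagonals has the
boundary connections of a $q$-grove. Each loop is the outer boundary of
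an interior component of $\omega$, or of a bounded face of $\omega$. By
Euler's formula there are $2k(\omega)+|\omega|$ loops, up to an
additive constant. The weight is therefore proportional to
$(\delta x)^{|\omega|}q^{k(\omega)}$.
\end{proof}

We record one more consequence of the fact that a move keeps the
pairing. As long as two vertices stay on the surface, the number of
curves separating them does not change, and neither does the number of
loops surrounding either one.

\subsection{Frozen regions}

By symmetry it is enough to study the corner $o=(0,0,n)$. Call an edge
of $T_n$ \emph{horizontal} if its ends have the same third coordinate.
For $v=(r,s,t)\in T_n$, let
\[Q(v)=\{(i,j,k)\in T_n : i\leq r,\ j\leq s\}\]
be the parallelogram between $o$ and $v$. We say that $v$ is
\emph{frozen} if, among the edges with both ends in $Q(v)$, the
horizontal ones are open and the others are closed. Denote this event
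by $\cF(v)$. The pairs $(r,s)$ with $r,s\geq1$ for which it occurs form
a Young diagram, the \emph{frozen region} at $o$.

\section{The arctic curve theorem}

We regard a $q$-grove as a configuration on the surface of $\pi_n$. For
a vertex $v=(r,s,t)$ of $T_n$, let $d(v)$ be the number of curves
separating $v$ from $o$, and let $J(v)$ be the number of these that are
loops. Fix a complex number $\nu$ with $\nu+\nu^{-1}=\delta$, and put
\[W(v)=\mathbf{1}\{d(v)=2(r+s)\}\,(\nu\delta)^{-J(v)}.\]
We will show that $\EE W(v)$ is a good substitute for $\PP(\cF(v))$,
compute it, and find its limit.

\subsection{Freezing probabilities}\label{sec:freeze}

\begin{lem}\label{lem:compare}
There is a constant $M$ with the following property. Among any $N$
vertices $v_i=(r+i,s,t-i)$, $0\leq i<N$, of $T_n$ with $r\geq N$ and
$s\geq1$, there is one for which
\[|\EE W(v_i)-\PP(\cF(v_i))|\leq MN^{-1/4}.\]
\end{lem}

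\begin{proof}
Consider first a single vertex $v=(r,s,t)$ with $r,s\geq1$, and put
$m=r+s$. Let $\cG(v)$ be the event that $d(v)=2m$ and $J(v)=0$.

Give a vertex $(i,j,k)$ of the surface the \emph{level} $i+j+n-k$. Then
$o$ has level $0$ and $v$ has level $2m$. The vertices of a tile have
levels $\ell-1,\ell,\ell,\ell+1$, and we call $\ell$ the level of the
tile. By a tile of $Q(v)$ we mean one whose long diagonal has both ends
in $Q(v)$. The event $\cF(v)$ says that in every tile of $Q(v)$ the
chosen diagonal joins the two vertices of equal level.

For each tile of $Q(v)$ there is a path of $2m$ surface edges from $o$
to $v$ that climbs along two sides of the tile. If $d(v)=2m$, no curve
crosses such a path twice. Hence
\[\cG(v)\subseteq\{d(v)=2m\}\subseteq\cF(v).\]
Every $v'\in Q(v)$ lies on such a path, so also
$\cG(v)\subseteq\cG(v')$.

On $\cF(v)$, the vertices of level $\ell$ on tiles of $Q(v)$ belong to
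a single cluster $C_\ell$. Let $\gamma_\ell$ be the curve between
$C_{\ell-1}$ and $C_\ell$, for $1\leq\ell\leq2m$. A tile of $Q(v)$ of
level $\ell$ is visited only by $\gamma_\ell$ and $\gamma_{\ell+1}$.
Let $D\geq0$ be the least integer such that
$\gamma_1,\ldots,\gamma_{2m-D}$ are distinct strands. Then
$\cG(v)=\cF(v)\cap\{D=0\}$. The vertex $(r,0,n-r)$ has $d=2r$ and $J=0$
in the ground configuration, and hence in every $q$-grove. The vertex
$(0,s,n-s)$ is similar, so $2m-D\geq2\max(r,s)$. Counting edges in the
rows of the parallelogram now shows that, for $1\leq j\leq D$, there
are at least $j/2$ tiles of $Q(v)$ of level $2m-j$.

We bound $D$ and $J(v)$ by switching diagonals. Let $\mathcal{S}$ be a
fixed set of tiles. Let $\mathcal{A}$ be an event on which these tiles
have prescribed diagonals and are visited by at most one strand.
Switching any subset of $\mathcal{S}$ then preserves the pattern, since
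the two ends of that strand can only be joined to each other. Each
switch changes the number of loops by at most one, so it multiplies the
weight by at least $\theta=x\min(\delta,\delta^{-1})$. The
configurations obtained from $\mathcal{A}$ in this way are all
different, and therefore
\begin{equation}\label{eq:switch}
\PP(\mathcal{A})\leq(1+\theta)^{-|\mathcal{S}|}.
\end{equation}

Suppose $D=j\geq1$. A walk in a tree cannot repeat an edge without
backtracking, so $\gamma_{2m-j+1}$ either is a loop or equals
$\gamma_{2m-j}$. Thus \eqref{eq:switch} applies to the tiles of $Q(v)$
of level $2m-j$. Suppose instead that $d(v)=2m$ and $J(v)=j\geq1$. A
strand cannot lie inside a loop, so the loops are the last $j$ of the
$\gamma_\ell$, and $D=j$. Now \eqref{eq:switch} applies to all tiles of
$Q(v)$ of level at least $2m-j$. We obtain
\begin{align}
\PP(\cF(v),\,D=j)&\leq(1+\theta)^{-j/2},\label{eq:D}\\
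\PP(d(v)=2m,\,J(v)=j)&\leq(1+\theta)^{-j^2/4}.\label{eq:J}
\end{align}
By \eqref{eq:J}, $\EE|W(v)|^2$ is bounded uniformly in $v$ and $n$.
Since $W(v)=1$ on $\cG(v)$ and $W(v)=0$ off $\cF(v)$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\EE W(v)-\PP(\cF(v))|\leq M_1\,\PP(\cF(v)\setminus\cG(v))^{1/2}.
\end{equation}

Finally let $l=\lfloor\sqrt N\rfloor$. If $\cF(v_i)$ holds with
$D\leq2l$, then $\cG(v_{i-l})$ holds. So \eqref{eq:D} gives
\[\PP(\cF(v_i)\setminus\cG(v_i))\leq
M_2(1+\theta)^{-l}+\PP(\cG(v_{i-l}))-\PP(\cG(v_i)).\]
The differences on the right sum to at most $l$ over $0\leq i<N$. The
left side is therefore $O(N^{-1/2})$ for some $i$, and \eqref{eq:CS}
finishes the proof.
\end{proof}

\subsection{An integral formula}\label{sec:formula}

Put
\[S(a,b)=1+\delta a+ab,\qquad \xi(a,b)=\frac{b-a}{S(a,b)}.\]
For $z=(z_1,\ldots,z_k)$ and $w=(w_1,\ldots,w_k)$ define
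\begin{gather*}
C(z,w)=\det\Big[\frac1{z_j-w_i}\Big],\qquad
I(z,w)=\det\Big[\frac{(1+\nu w_i)(1+z_j/\nu)}{(z_j-w_i)\,S(w_i,z_j)}\Big],\\
X(z,w)=\prod_{i,j=1}^k\frac{S(z_i,w_j)\,S(w_j,z_i)}{S(z_i,z_j)\,S(w_i,w_j)}.
\end{gather*}

\begin{thm}\label{thm:formula}
Let $v=(r,s,t)\in T_n$ with $r,s\geq1$ and $t\geq r+s$, and let
\begin{equation}\label{eq:f}
f(y)=y^t\Big(\frac{y+Y}{y-x}\Big)^s\Big(\frac{1-xy}{1+Yy}\Big)^r.
\end{equation}
Then
\begin{equation}\label{eq:series}
\EE W(v)=1+\sum_{k\geq1}\frac1{k!^2}\oint\!\cdots\!\oint
I(z,w)\,C(z,w)\,X(z,w)\prod_{j=1}^k\frac{f(z_j)}{f(w_j)}
\frac{dz_j\,dw_j}{(2\pi i)^2},
\end{equation}
where the $z_j$ run around $x$, and the $w_j$ around $1/x$, on small
positively oriented circles. The terms with $k>\min(r,s)$ vanish.
\end{thm}

The quantity $\EE W(v)$ is an analogue of the emptiness formation
probability of Colomo and Pronko \cite{CP}, whose integral
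representations also contain an Izergin--Korepin determinant. To
compute it we orient the curves, following Baxter, Kelland and Wu
\cite{BKW}.

Let $V=\mathbb{C}^2$ have basis $|0\rangle,|1\rangle$, and define an
operator on $V\otimes V$ by
\[E=\big(\nu^{1/2}|01\rangle+\nu^{-1/2}|10\rangle\big)
\big(\nu^{1/2}\langle01|+\nu^{-1/2}\langle10|\big).\]
Write $E_i$ for $E$ acting on factors $i$ and $i+1$ of a tensor power
of $V$. These operators preserve the number of $1$'s, and they satisfy
$E_i^2=\delta E_i$ and $E_iE_{i\pm1}E_i=E_i$. Put $m=r+s$. On
$V^{\otimes m}$ define
\begin{gather*}
\langle L|=\sum_{\eta\in\{0,1\}^m}
(-\nu)^{\#\{i<j\,:\,\eta_i=1,\ \eta_j=0\}}\langle\eta|,\\
A(y_1,\ldots,y_m)=(\mathrm{id}\otimes\langle0|)\,
(1+y_mE_m)\cdots(1+y_1E_1)\,(|0\rangle\otimes\mathrm{id}).
\end{gather*}
Notice that $\langle L|E_i=0$ and $\langle L|0^s1^r\rangle=1$. The
operator $A$ can move $1$'s only to the right, so
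\begin{equation}\label{eq:extreme}
A|0^s1^r\rangle=y_{s+1}\cdots y_m|0^s1^r\rangle,\qquad
\langle1^r0^s|A=y_1\cdots y_r\langle1^r0^s|.
\end{equation}

\begin{lem}\label{lem:6v}
Under the hypotheses of Theorem \ref{thm:formula},
\[\EE W(v)=x^{rs+rt}\,\langle L|A^t|1^r0^s\rangle,\]
where the first $r$ arguments of $A$ equal $1/x$ and the last $s$ equal
$x$.
\end{lem}

\begin{proof}
All cubes of $B=[0,r]\times[0,s]\times[0,t]$ belong to $\pi_n$. Add
them first. The vertex $v$ is then on the surface, and $d(v)$ and
$J(v)$ do not change afterwards. Outside the hexagon of $B$ we still
have the ground configuration. It prolongs the strands of this hexagon,
and it contributes $n-t=m$ further strands that separate the hexagon
from $o$. So we may work in the hexagon of $B$, with the full stack and
the law given by Theorem \ref{thm:shuf}(a). The condition $d(v)=2m$
becomes the condition that $m$ curves separate $v$ from $o'=(0,0,t)$.

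We sweep across the hexagon with paths from $(0,s,0)$ to $(r,0,t)$. The
initial path takes $t$ steps $e_3$, then $s$ steps $-e_2$, then $r$
steps $e_1$. The final path takes the same steps in reverse order.
Passing over a tile exchanges two consecutive steps. Attach a copy of
$V$ to each step. Let a tile act by $x+E$ if it exchanges $e_3$ and
$e_1$, and by $1+xE$ otherwise. In each case the term containing $x$
corresponds to the long diagonal, and the term containing $E$ to the
diagonal that makes the curves turn back.

Read the state $0$ as a curve crossing the path in the direction of the
sweep, and $1$ as a curve crossing against it. A matrix element of the
product of the tile operators is then a sum over configurations with
oriented curves. A curve gains $\nu^{1/2}$ or $\nu^{-1/2}$ each time it
turns back, according to the sense of the turn. Since curves are
simple, a loop gains $\nu$ or $\nu^{-1}$ according to its orientation,
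and the factor gained by a strand depends only on its ends and its
orientation.

Put the state $|0^t0^s1^r\rangle$ on the initial path and
$\langle L|\otimes\langle0^t|$ on the final path. This makes strands
enter the hexagon all along $\partial_1$ and leave it all along
$\partial_2$, and it places $\langle L|$ on $\partial_3$. No strand can
have both ends on $\partial_1$, or both on $\partial_2$. If some strand
has both ends on $\partial_3$, an innermost one has adjacent ends, and
its two orientations cancel by the definition of $\langle L|$. So only
the pattern $\tau$ contributes. Its strands have forced orientations
and gain a fixed factor $\chi$, and by Theorem \ref{thm:shuf}(a) the
matrix element equals $\chi$ for every stack in $B$. For the empty
stack, the sweep first moves the steps $e_3$ to the end and then passes
over the floor. By \eqref{eq:extreme} the first stage fixes
$|0^s1^r\rangle$, and the second stage fixes $\langle L|$. Hence
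$\chi=1$.

For the full stack, the sweep passes first over the top face of $B$.
Restrict the sum by requiring that the last $m$ steps then carry the
state $1^r0^s$. Each of the $rs$ tiles of the top face must turn $01$
into $10$, so the restricted sum is
$x^{rs}\,x^{rt}\langle L|A^t|1^r0^s\rangle$.

It remains to evaluate the restricted sum in terms of curves. Let $P$
be the path from $o'$ through $(r,0,t)$ to $v$ along two sides of the
top face. Since the number of $1$'s is conserved, the restriction says
exactly that all $m$ edges of $P$ are crossed out of the top face.
Successive crossings of $P$ by one curve have opposite directions. So
the restriction holds if and only if $m$ different curves cross $P$,
thereby separating $v$ from $o'$, and each has a prescribed
orientation.

We check that the patterns other than $\tau$ still cancel. Suppose that
$j\geq1$ strands have both ends on $\partial_3$, and that none has both
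ends on $\partial_1$ or on $\partial_2$. Counting ends shows that $t+j$
strands join $\partial_1$ to $\partial_2$, and each of them separates
$o'$ from $\partial_3$. If a strand with both ends on $\partial_3$
separated $v$ from $o'$, these $t+j$ strands would do so as well. This
is impossible because $t\geq m$. Thus the innermost strand used above
does not cross $P$, and its two orientations cancel as before.

In the pattern $\tau$, every strand enters through $\partial_1$ or
leaves through $\partial_2$. All strands therefore have $o'$ on the
same side as does the strand leaving through the first edge of $P$, so
those that cross $P$ have the prescribed orientation. The $J(v)$ loops
crossing $P$ must all be oriented alike. A smallest loop around $v$
with this orientation turns twice in the state $10$, so each of these
loops has weight $\nu^{-1}$ in place of $\delta$. The restricted sum is
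therefore $\EE W(v)$.
\end{proof}

To diagonalize $A$, think of each tensor factor as carrying a
parameter. If factors $i$ and $i+1$ carry $a$ and $b$, we
\emph{exchange} the two parameters by applying
$R_i(a,b)=1+\xi(a,b)E_i$. The relations among the $E_i$ give
$R_i(b,a)R_i(a,b)=1$ and
\begin{equation}\label{eq:YB}
R_1(a,b)(1+bE_2)(1+aE_1)=(1+aE_2)(1+bE_1)R_2(a,b).
\end{equation}
Consequently
\begin{equation}\label{eq:exchange}
R_i(a,b)\,A(\ldots,a,b,\ldots)=A(\ldots,b,a,\ldots)\,R_i(a,b),\qquad
\langle L|R_i(a,b)=\langle L|.
\end{equation}
For two lists of parameters $w$ and $z$, let $\Theta(w,z)$ be the
product of exchanges that carries $(w,z)$ to $(z,w)$, exchanging each
$w_i$ with each $z_j$ once. The next lemma is the determinant formula
of Izergin and Korepin \cite{I,K}. We recall the proof in order to fix
the normalization.

\begin{lem}\label{lem:IK}
For lists of length $k$ we have
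$\langle1^k0^k|\Theta(w,z)|1^k0^k\rangle=I(z,w)/C(z,w)$.
\end{lem}

\begin{proof}
Since $\xi(\xi(a,b),\xi(a,c))=\xi(b,c)$, equation \eqref{eq:YB} gives
the Yang--Baxter equation for exchanges. Exchanges fix $|00\rangle$ and
$|11\rangle$, so the left side is symmetric in $w$ and in $z$, as is
the right side. The state attached to $z_1$ must change from $0$ to $1$
at some exchange, which contributes
\[\langle10|R(w_i,z_1)|10\rangle=
\frac{(1+\nu w_i)(1+z_1/\nu)}{S(w_i,z_1)}.\]
Hence multiplication by $\prod_iS(w_i,z_1)/(1+z_1/\nu)$ turns the left
side into a polynomial in $z_1$ of degree less than $k$. By Cauchy's
formula for $C$, it does the same to the right side. At $z_1=w_k$ the
first exchange is the identity, and both sides reduce to the case
$k-1$. By symmetry and induction the two polynomials agree at $k$
points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Take generic parameters $a=(a_1,\ldots,a_r)$ near $1/x$ and
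$b=(b_1,\ldots,b_s)$ near $x$. When an argument of $\xi$ is a list, we
take the product over its entries. By \eqref{eq:crit} we have
$\xi(x,1/x)=x$. So Lemma \ref{lem:6v} says that $\EE W(v)$ is the limit
of
\[\Phi=\xi(b,a)\,(a_1\cdots a_r)^{-t}\,
\langle L|A(a,b)^t|1^r0^s\rangle\]
as $a_i\to1/x$ and $b_j\to x$.

We build eigenvectors of $A(a,b)$ from exchanges, in the manner of
\cite{MS}. Let $U$ consist of $r$ of the $m$ parameters and let $U'$
consist of the others. Let $\Pi$ be a product of exchanges carrying
$(a,b)$ to $(U,U')$. By \eqref{eq:extreme} and \eqref{eq:exchange},
\[\langle1^r0^s|\Pi\qquad\text{and}\qquad
\Pi^{-1}\Theta(U',U)|0^s1^r\rangle\]
are left and right eigenvectors with eigenvalue $\prod_{y\in U}y$.
Their pairing is $\xi(U',U)$, and $\langle L|$ takes the value $1$ on
the right eigenvector. This gives $\binom mr$ distinct eigenvalues on
the space of states with $r$ ones, which has dimension $\binom mr$.
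Therefore
\[\langle L|A(a,b)^t|1^r0^s\rangle=\sum_U
\frac{\langle1^r0^s|\Pi|1^r0^s\rangle}{\xi(U',U)}\prod_{y\in U}y^t.\]

Say that $U$ arises from $a$ by removing $k$ entries $w$ and adjoining
$k$ entries $z$ of $b$. We may choose $\Pi$ to move $w$ to the end of
$a$ and $z$ to the start of $b$, which fixes $|1^r0^s\rangle$, and then
to apply $\Theta(w,z)$. Lemma \ref{lem:IK} yields
\begin{equation}\label{eq:subsets}
\Phi=\sum_{k\geq0}\ \sum_{z,w}\frac{I(z,w)}{C(z,w)}\,
\frac{\xi(z,a)\,\xi(b,w)\prod_j(z_j/w_j)^t}
{\xi(z,w)\,\xi(w,z)\,\xi(w,a\setminus w)\,\xi(b\setminus z,z)},
\end{equation}
where $z\subseteq b$ and $w\subseteq a$ have $k$ elements each.

Now evaluate the right side of \eqref{eq:series} by residues, with
$f(y)$ replaced by $y^t\xi(y,a)/\xi(b,y)$. The poles are simple, at
$z_j\in b$ and $w_j\in a$, and the determinants vanish if two variables
take the same pole. The residue of $1/\xi(b_j,y)$ at $b_j$ is
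$S(b_j,b_j)$, and that of $1/\xi(y,a_j)$ at $a_j$ is $-S(a_j,a_j)$. By
Cauchy's formula,
\[C(z,w)^2X(z,w)=
\frac{(-1)^k\prod_{i\neq j}\xi(z_i,z_j)\,\xi(w_i,w_j)}
{\xi(z,w)\,\xi(w,z)\prod_jS(z_j,z_j)\,S(w_j,w_j)}.\]
So the residues are the terms of \eqref{eq:subsets}, each occurring
$k!^2$ times. As $a_i\to1/x$ and $b_j\to x$, the function
$y^t\xi(y,a)/\xi(b,y)$ tends to a nonzero constant multiple of
\eqref{eq:f}, uniformly on the contours. This proves the theorem.
\end{proof}

For example, when $r=s=1$ the formula simplifies to
$1-x^{2t}(1+\nu x)$. To check this directly, stack $t$ cubes in a
column. The top tile is still short with probability $x^{2t}$. With
probability $\delta x^{2t+1}$ the last cube creates a loop around $v$,
and in all other cases $W(v)=1$.

\subsection{Asymptotic analysis}\label{sec:asym}

We first examine the functions in \eqref{eq:kappa}. By \eqref{eq:crit}
we have $Y=(1-2x^2)/x^3$, and it follows that $h$ decreases from
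$\infty$ to $1$ on $(x,1/x)$. Put $H(u)=h(e^u)$. For $y=e^u$ in this
interval,
\[\frac{H''(u)}{y}=\frac{x(y+x)}{(y-x)^3}-\frac{Y(Y-y)}{(y+Y)^3}
>\frac{x^3(1+x^2)}{(1-x^2)^3}-\frac{x^3}{1-2x^2}>0.\]
The last inequality is equivalent to $2-5x^2+x^4>0$, which holds since
$x^2<1/3$. So for $r,s>0$ the infimum defining $\kappa(r,s)$ is
attained at a unique point, and
\begin{equation}\label{eq:big}
\kappa(r,s)>r+s.
\end{equation}
The function $\kappa$ is continuous, increasing and homogeneous of
degree one, with $\kappa(r,0)=r$ and $\kappa(0,s)=s$. In the triangle
$r+s+t=1$, the equation $t=\kappa(r,s)$ therefore defines an arc
joining the midpoints of two sides. This arc and its two rotations form
the \emph{arctic curve}.

Given a point $(r_0,s_0,t_0)$ of the arc with $r_0,s_0>0$, let
$c\in(x,1/x)$ be the point where the infimum is attained, and define
$\sigma>0$ by
\[2\sigma^3=s_0H''(\log c)+r_0H''(-\log c).\]
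Let $F_2$ be the GUE Tracy--Widom distribution function \cite{TW}.

\begin{thm}[Arctic Curve]\label{thm:main}
Fix $q>0$, and consider a $q$-grove of order $n$ as $n\to\infty$.
\begin{enumerate}
\item[(a)] For every $\epsilon>0$, the following holds with probability
tending to $1$. Among the vertices $(r,s,t)$ with $r,s\geq1$, all those
with $t\geq\kappa(r,s)+\epsilon n$ are frozen, and none of those with
$t\leq\kappa(r,s)-\epsilon n$ is frozen.
\item[(b)] Let $(r_0,s_0,t_0)$, $c$ and $\sigma$ be as above, and let
$\lambda\in\mathbb{R}$. Suppose that the vertices
$v_n=(r_n,s_n,t_n)=n(r_0,s_0,t_0)+O(n^{1/3})$ satisfy
\[\frac{t_n-s_nh(c)-r_nh(1/c)}{\sigma n^{1/3}}\longrightarrow\lambda.\]
Then $\PP(v_n\text{ is frozen})\to F_2(\lambda)$.
\end{enumerate}
\end{thm}

In terms of the frozen Young diagram, part (b) says that if $\Lambda_n$
is the length of row $\lfloor s_0n\rfloor$, then
\[\frac{1+h(1/c)}{\sigma n^{1/3}}\,(r_0n-\Lambda_n)\]
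converges in distribution to $F_2$. The theorem rests on one lemma.

\begin{lem}\label{lem:limit}
For vertices $v_n$ as in Theorem \ref{thm:main}(b), we have
$\EE W(v_n)\to F_2(\lambda)$.
\end{lem}

We deduce the theorem first and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:compare} with $N=\lfloor n^{1/4}\rfloor$ on each
side of $v_n$. We get vertices $v_n^\pm$ within distance $N$ of $v_n$
such that
\[\cF(v_n^+)\subseteq\cF(v_n)\subseteq\cF(v_n^-),\qquad
\EE W(v_n^\pm)-\PP(\cF(v_n^\pm))\to0.\]
Both sequences satisfy the hypotheses of Lemma \ref{lem:limit} with the
same $\lambda$. This proves (b).

Let $(r_0,s_0,t_0)$ be any interior point of the arc and let $\eta>0$.
Since $F_2(\infty)=1$ and $F_2(-\infty)=0$, part (b) and monotonicity
show that with probability tending to $1$ the rescaled frozen region
contains the rectangle $\{r<(1-\eta)r_0,\ s<(1-\eta)s_0\}$ and misses
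the quadrant $\{r>(1+\eta)r_0,\ s>(1+\eta)s_0\}$. Finitely many such
rectangles cover the compact set $\{t\geq\kappa(r,s)+\epsilon\}$. This
proves the first half of (a), at all three corners.

The quadrants cover the compact set $\{t\leq\kappa(r,s)-\epsilon\}$
except for its points with $r=0$ or $s=0$. If $s=0$, then
$r\geq t+\epsilon=\kappa(s,t)+\epsilon$. With probability tending to
$1$, a neighborhood of such a point lies in the frozen region of the
corner $(n,0,0)$. Horizontal edges are closed there, so no vertex there
with $r,s\geq1$ is frozen with respect to $o$. The case $r=0$ is
symmetric, and compactness gives the second half of (a).
\end{proof}

The proof of Lemma \ref{lem:limit} takes place in the open disc
$\Omega$ with diameter $[x/2,\,2/x]$. Two claims show that this disc is
large enough to hold good contours and small enough to control the
product $X$. Put $\beta=x/2+2/x$, so that $\partial\Omega$ has the
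equation $|y|^2+1=\beta\operatorname{Re}y$. Let
\[g(y)=t_0\log|y|+s_0\log\Big|\frac{y+Y}{y-x}\Big|
+r_0\log\Big|\frac{1-xy}{1+Yy}\Big|+\text{const},\]
with the constant chosen so that $g(c)=0$. This function is harmonic in
$\Omega$, except that $g(x)=+\infty$ and $g(1/x)=-\infty$. On the
interval $(x,1/x)$ we have
\begin{equation}\label{eq:deriv}
yg'(y)=t_0-s_0h(y)-r_0h(1/y).
\end{equation}
So $g$ is strictly decreasing there, and for complex $y$ near $c$,
\begin{equation}\label{eq:cubic}
g(y)=-\frac{\sigma^3}{3c^3}\operatorname{Re}(y-c)^3+O(|y-c|^4).
\end{equation}

\begin{cl}\label{cl:contours}
There are simple closed polygons $\Gamma$ and $\Gamma'$ in $\Omega$,
surrounding $x$ and $1/x$ respectively, with disjoint interiors and the
following properties. The polygon $\Gamma$ leaves $c$ in the directions
$e^{\pm2\pi i/3}$, and $g<0$ on $\Gamma\setminus\{c\}$. The polygon
$\Gamma'$ leaves $c$ in the directions $e^{\pm\pi i/3}$, and $g>0$ on
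$\Gamma'\setminus\{c\}$.
\end{cl}

\begin{proof}[Proof of Claim \ref{cl:contours}]
For real $a$ and $y\in\partial\Omega$ we have
\[|y-a|^2=(1-2a/\beta)|y|^2+a^2-2a/\beta.\]
Since $x\beta>2$, each of $|y+Y|$, $|1-xy|$, $|y|/|y-x|$ and
$|y|/|1+Yy|$ increases with $|y|$ on $\partial\Omega$. By
\eqref{eq:big}, so does $|y|^{t_0-r_0-s_0}$. Hence $g$ increases along
the upper semicircle from $x/2$ to $2/x$.

In the open upper half of $\Omega$, let $\mathcal{U}$ be the component
of $\{g<0\}$ containing a short segment from $c$ in the direction
$e^{2\pi i/3}$. By the minimum principle, the closure of $\mathcal{U}$
contains a boundary point $y_0$ of the half-disc with $g(y_0)<0$.

Suppose that $y_0\in(c,2/x)$. Then a simple polygonal arc in
$\mathcal{U}$, starting along that segment, joins $c$ to $y_0$.
Together with its mirror image it bounds a domain that does not contain
$x$. There $g$ is subharmonic, so $g\leq0$. But the domain contains a
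short segment from $c$ in the direction $e^{\pi i/3}$, which
contradicts \eqref{eq:cubic}.

So $y_0$ lies in $(x/2,x)$ or on the semicircle. In the second case
$g<0$ near the whole arc from $x/2$ to $y_0$. In either case a simple
polygonal arc in $\mathcal{U}$, starting along the given segment, joins
$c$ to a point of $(x/2,x)$. This arc and its mirror image form
$\Gamma$. The same argument for $-g$, with left and right exchanged,
gives $\Gamma'$. The two polygons meet only at $c$, since $g$ has
opposite signs on them. Their interiors meet the real axis on opposite
sides of $c$, and so are disjoint.
\end{proof}

\begin{cl}\label{cl:bound}
The function $S$ has no zero on $\Omega\times\Omega$. For each compact
set $\mathcal{K}\subset\Omega$ there is a constant $M$ such that
\[|C(z,w)\,X(z,w)|\leq\big(M\sqrt k/\epsilon\big)^k\]
for all $k\geq1$, all $\epsilon\in(0,1]$, and all
$z,w\in\mathcal{K}^k$ with $\min_{i,j}|z_i-w_j|\geq\epsilon$.
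\end{cl}

\begin{proof}[Proof of Claim \ref{cl:bound}]
Write $S(a,b)=(b+\delta)(a-\psi(b))$, where $\psi(b)=-1/(b+\delta)$.
The discs $\Omega$ and $\psi(\Omega)$ lie in the right and left
half-planes, which gives the first assertion. Their closures are
disjoint, so for some $\rho\in(0,1)$ a M\"obius map $\phi_1$ sends them
to $\{|y|<1\}$ and $\{|y|>1/\rho\}$. The cross-ratio of the ends of
their real diameters gives
\[\Big(\frac{1-\rho}{1+\rho}\Big)^2
=\frac{S(x/2,2/x)\,S(2/x,x/2)}{S(x/2,x/2)\,S(2/x,2/x)}
=\frac{4+2\delta\beta+\delta^2}{(\delta+\beta)^2}.\]
This is at least $1/9$ provided that $36+16\delta\beta\geq\beta^2$,
which is clear when $\beta\leq6$. When $\beta>6$ we have $x<1/2$, so
$\delta=(1-3x^2)/x^3>1/x>\beta/3$, and it holds again. Therefore
$\rho\leq1/2$ for every $q$.

Let $\mu$ be the signed measure with mass $+1$ at each $z_j$ and $-1$
at each $w_j$. For a M\"obius map $\phi$ from $\Omega$ onto the unit
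disc, put
\[\mathcal{E}=-\iint\log\big|1-\phi(a)\overline{\phi(b)}\big|\,
d\mu(a)\,d\mu(b)=\sum_{l\geq1}\frac1l\Big|\int\phi^l\,d\mu\Big|^2.\]
Changing $\phi$ multiplies $1-\phi(a)\overline{\phi(b)}$ by a function
of $a$ and a function of $b$. Since $\mu$ has total mass zero,
$\mathcal{E}$ does not depend on $\phi$. Both $\phi_1$ and
$\phi_2=1/(\rho\,\phi_1\circ\psi)$ are maps of this kind, and $S(a,b)$
equals $1-\rho\phi_1(a)\phi_2(b)$ times nonvanishing functions of $a$
and of $b$. The Cauchy--Schwarz inequality now gives
\[\log|X|=-\iint\log|S|\,d\mu\,d\mu
=\operatorname{Re}\sum_{l\geq1}\frac{\rho^l}{l}
\int\phi_1^l\,d\mu\int\phi_2^l\,d\mu\leq\frac{\mathcal{E}}2.\]

Put $\hat z_j=\phi_1(z_j)$ and $\hat w_j=\phi_1(w_j)$, and let $*$
denote complex conjugation. Cauchy's formula for the two lists
$(\hat z,1/\hat w^*)$ and $(\hat w,1/\hat z^*)$ shows that
\[|C(\hat z,\hat w)|^2e^{\mathcal{E}}=\left|\det\begin{pmatrix}
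(\hat z_i-\hat w_j)^{-1}&-(1-\hat z_i\hat z_j^*)^{-1}\\[2pt]
(1-\hat w_i^*\hat w_j)^{-1}&(\hat z_j^*-\hat w_i^*)^{-1}
\end{pmatrix}\right|.\]
This matrix has size $2k$, and its entries are at most $M_1/\epsilon$
in modulus, where $M_1$ depends only on $\mathcal{K}$. By Hadamard's
inequality its determinant is at most $(2k)^k(M_1/\epsilon)^{2k}$.
Finally
$|C(z,w)|=|C(\hat z,\hat w)|\prod_j|\phi_1'(z_j)\phi_1'(w_j)|^{1/2}$.
Taking square roots proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
By \eqref{eq:big}, Theorem \ref{thm:formula} applies to $v_n$ for large
$n$. Write $f_n$ for the function \eqref{eq:f}. Cut off the corners of
$\Gamma$ and $\Gamma'$ at $c$ by vertical segments joining the points
at distance $n^{-1/3}$ from $c$. The resulting contours $\Gamma_n$ and
$\Gamma_n'$ lie in a fixed compact subset of $\Omega$, and the distance
between them is of order $n^{-1/3}$. The only poles of the integrand in
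$\Omega$ are at $z_j=x$, $w_j=1/x$ and $z_i=w_j$. So we may use
$\Gamma_n$ for the $z_j$ and $\Gamma_n'$ for the $w_j$.

On these contours
\[\log|f_n(y)/f_n(c)|=ng(y)+O(n^{1/3}|y-c|).\]
By \eqref{eq:cubic} and Claim \ref{cl:contours}, there is an $\alpha>0$
such that $g\leq-\alpha|y-c|^3$ on $\Gamma$ and $g\geq\alpha|y-c|^3$ on
$\Gamma'$. Consequently $|f_n(y)/f_n(c)|$ on $\Gamma_n$, and its
reciprocal on $\Gamma_n'$, are
\begin{equation}\label{eq:decay}
O\big(e^{-\alpha n|y-c|^3/2}\big).
\end{equation}
The integral of this bound along either contour is $O(n^{-1/3})$.
Hadamard's inequality bounds $|I|$ by $(M\sqrt k\,n^{1/3})^k$, and
Claim \ref{cl:bound} gives a bound of the same form for $|CX|$. The
$k$th term of \eqref{eq:series} is therefore at most $M_2^kk^k/k!^2$,
with $M_2$ independent of $n$ and $k$. This is summable, so we may pass
to the limit term by term.

Fix $k$ and substitute $y=c(1+\zeta/(\sigma n^{1/3}))$ in every
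variable. By \eqref{eq:deriv}, \eqref{eq:cubic} and the hypothesis on
$v_n$,
\[f_n(y)/f_n(c)\longrightarrow e^{\lambda\zeta-\zeta^3/3}.\]
The product $X$ is bounded and tends to $1$. So does
$(1+\nu w_i)(1+z_j/\nu)/S(w_i,z_j)$, because
$S(c,c)=(1+\nu c)(1+c/\nu)$. The contour $\Gamma_n$ passes $c$ going
upward and $\Gamma_n'$ passes it going downward. By \eqref{eq:decay}
and dominated convergence, the $k$th term tends to
\begin{equation}\label{eq:airy}
\frac{(-1)^k}{k!^2}\int\!\cdots\!\int
\det\Big[\frac1{w_i-z_j}\Big]^2\prod_{j=1}^k
\frac{e^{w_j^3/3-\lambda w_j}}{e^{z_j^3/3-\lambda z_j}}
\frac{dz_j\,dw_j}{(2\pi i)^2}.
\end{equation}
Here the $z_j$ run from $\infty e^{-2\pi i/3}$ to $\infty e^{2\pi i/3}$
in the left half-plane, and the $w_j$ run from $\infty e^{-\pi i/3}$ to
$\infty e^{\pi i/3}$ in the right half-plane.

By definition $F_2(\lambda)=\det(1-K)$ on $L^2(\lambda,\infty)$, where
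$K$ is the Airy kernel
\[K(a,b)=\iint\frac{e^{w^3/3-aw}}{e^{z^3/3-bz}}\,
\frac{dz\,dw}{(2\pi i)^2(w-z)}\]
with the same contours. In the $k$th term of the Fredholm series,
integrate out the real variables and symmetrize in the $z_j$. The
result is \eqref{eq:airy}, and the lemma follows.
\end{proof}

\section{How the curve depends on $q$}

The infimum in \eqref{eq:kappa} is attained at $y=e^u$ when
$sH'(u)=rH'(-u)$. The arc is therefore given by
\[(r:s:t)=\big(H'(u):H'(-u):H(u)H'(-u)+H(-u)H'(u)\big),\qquad x<y<1/x.\]
The right side is rational in $y$, so the arc is algebraic. On the axis
$r=s$ we have $y=1$ and $h(1)=(1+x)^2/(1+x-x^2)$. Along this axis the
frozen region covers the fraction
\[\frac1{1+h(1)}=\frac{1+x-x^2}{2+3x}\]
of the altitude of the triangle. This fraction increases strictly from
$1/3$ to $1/2$ as $q$ increases from $0$ to $\infty$, so different
values of $q$ have different arctic curves.

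At $q=0$ the formulas give $1/h(y)+1/h(1/y)=1$, and hence
$\kappa(r,s)=(\sqrt r+\sqrt s)^2$. This is the inscribed circle of
\cite{PS}. As $q\to\infty$ we have $h(1)\to1$. Since
$r+s\leq\kappa(r,s)\leq(r+s)h(1)$, the arcs tend to the segments
joining the midpoints of the sides.

For percolation, $x=p/(1-p)$ with $p=2\sin(\pi/18)$. Theorem
\ref{thm:shuf} shows that the event on which we condition has
probability exactly $(1-p)^{3n(n+1)/2}$, which is also the probability
that every edge is closed. The relation $x^3+3x^2=1$ reduces the
fraction above to $x/(1+x)$. So each frozen corner covers a fraction of
the altitude equal to the critical probability $p=0.347\ldots$.

\section{Further questions on $q$-groves}

\subsection{The frozen boundary}
Theorem \ref{thm:main}(b) describes one point of the boundary at a
time. We expect convergence to the Airy process on the scale $n^{2/3}$
along the curve, as in \cite{J} and \cite{LZ}, but we have not proved
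it. The theorem also excludes $q=0$ itself, because the switching
argument in Lemma \ref{lem:compare} creates loops.

\subsection{Biased $q$-groves}
Theorem \ref{thm:shuf} holds with the same proof if the long tiles in
the three directions have positive weights $x_1,x_2,x_3$ with
\[x_1x_2+x_1x_3+x_2x_3+\delta x_1x_2x_3=1.\]
At $\delta=0$ these are the groves with a drift of \cite{PS}. Their
arctic ellipse need not touch the sides at the midpoints, so the
hypothesis $t\geq r+s$ of Lemma \ref{lem:6v} can fail on part of the
curve. A full treatment of the biased model would have to deal with
strands that return to $\partial_3$ around $v$.

\subsection{The temperate zone}
Our formula says nothing about edge probabilities inside the arctic
curve. It is natural to guess that for $q\leq4$ the center of a large
$q$-grove looks like the unconditioned critical model. For $q>4$, the
analogy with the antiferroelectric six-vertex model suggests an ordered
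region of positive area at the center. Is there a second arctic curve
around it?

\end{document}
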